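\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Qbar}{\bar{\mathbf{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\dist}{dist}
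\DeclareMathOperator{\tr}{tr}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{subsection}
\renewcommand{\theenumi}{\alph{enumi}}
\begin{document}

\title{The Tate--Voloch problem for Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A torsion point of a torus cannot come $p$-adically close to a given subvariety without
lying on it. We determine which CM points of the Siegel modular variety behave in the same
way. The property holds, for all subvarieties over $\bC_p$, for the CM abelian varieties
that acquire no new endomorphisms modulo $p$, and it fails for the isogeny class of any
other. We prove the positive statement for every Shimura variety of abelian type and every
prime. It applies in particular to all $\mu$-ordinary special points.
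\end{abstract}

\maketitle

\section*{Introduction}

Tate and Voloch~\cite{TV} proved that the torsion points of an algebraic torus over $\bC_p$
keep their distance from every closed subvariety: those which do not lie on it are
$p$-adically bounded away from it. Statements about torsion points usually have counterparts
for special points on Shimura varieties, but this one does not survive a literal
translation. Habegger~\cite{Habegger} found singular moduli with supersingular reduction
which converge $p$-adically to another singular modulus.

He also showed that the statement is correct for the ordinary CM points on a power of the
$j$-line. Qiu~\cite{Qiu} extended this to the ordinary CM points on the moduli space $\cA_g$
of principally polarized abelian varieties, for subvarieties defined over a finite extension
of $W(\bar\bF_p)[1/p]$. On other Shimura varieties there may be no ordinary points at all,
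and Qiu raised the problem of treating the $\mu$-ordinary special points on Shimura
varieties of Hodge type. (See also Voloch's survey~\cite{Voloch}.) Behind this lies a more
basic question. Which special points keep their distance?

The purpose of this paper is to show that the answer is governed by the endomorphisms of the
reduction. If $A$ is a CM abelian variety over $\bC_p$, write $\bar A$ for its reduction over
$\bar\bF_p$, and write $\End^0$ for $\bQ\otimes\End$. Thus $\End^0(A)\subseteq\End^0(\bar A)$.

\begin{theorem}\label{thm:siegel}
Let $p$ be any prime number.
\begin{enumerate}
\item For every closed subvariety $Z$ of $\cA_g$ over $\bC_p$, there is an $\varepsilon>0$
such that every CM point $A$ with $\End^0(A)=\End^0(\bar A)$ and $\dist(A,Z)<\varepsilon$
lies on $Z$.
\item Every CM point $A$ with $\End^0(A)\neq\End^0(\bar A)$ is a $p$-adic limit of other CM
points, all isogenous to $A$.
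\end{enumerate}
\end{theorem}

So the points in (a) form the largest union of CM isogeny classes for which the theorem of
Tate and Voloch remains true. They include the ordinary CM points and, as soon as $g\geq 2$,
many others.

The condition in (a) makes sense on any Shimura variety. The Mumford--Tate torus of a
special point has a subtorus generated by Frobenius, and we call the point \emph{$p$-rigid}
if the two tori have the same centralizer in the ambient group~(\ref{sub:rigid}). Every
$\mu$-ordinary special point is $p$-rigid~(\ref{sub:mu-ordinary}). Therefore the following
theorem includes a solution to Qiu's problem.

\begin{theorem}\label{thm:main}
Let $S$ be a Shimura variety of abelian type, and let $Z$ be a closed subvariety of $S$ over
$\bC_p$. Then there are finitely many special subvarieties $Y_1,\dots,Y_r\subseteq Z$ and an
$\varepsilon>0$ such that every $p$-rigid special point $x$ with $\dist(x,Z)<\varepsilon$
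lies on one of the $Y_j$.
\end{theorem}

Nothing is assumed about $p$, about the level at $p$, or about the reduction of $S$.

The proof rests on the fact that, at a special point, Frobenius lifts to characteristic
zero. It does so in two ways. First, it lifts to an endomorphism of the abelian variety, up
to isogeny, and this endomorphism preserves the Hodge classes of every nearby point. That
is how we treat special subvarieties. Second, Frobenius and inertia act on the point through
Hecke operators at $p$. It follows that a subvariety which is approximated by special points
has a stabilizer with a large normalizer, and this forces the subvariety to be special.

The first step has to be uniform in the special point, whose conductor can be divisible by
any power of $p$. The uniformity comes from the following result.

\begin{theorem}\label{thm:splitting}
There is an integer $c$, depending only on $g$ and $p$, with the following property. Let $A$
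be a CM abelian variety of dimension $g$ over $\bC_p$, and let $e$ be the projector of
$H^1_{\dR}(A)$ onto $H^0(A,\Omega^1)$ which commutes with the complex multiplications. Then
$p^ce$ preserves the de Rham cohomology of the smooth proper integral model of $A$.
\end{theorem}

The paper is arranged as follows. Section~\ref{sec:rigid} defines $p$-rigid points.
Section~\ref{sec:examples} gives examples and proves~\ref{thm:siegel}(b).
Section~\ref{sec:limits} restates~\ref{thm:main} as an assertion about limits of sequences.
Section~\ref{sec:splitting} proves~\ref{thm:splitting}, and does not involve Shimura
varieties. The two main steps are carried out in sections~\ref{sec:special}
and~\ref{sec:hecke}. Section~\ref{sec:variants} records two consequences and the limits of
the method.

\section*{Other work}

The papers of Habegger and Qiu are the closest to this one. The division of the problem into
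special and non-special subvarieties appears in Habegger~\cite{Habegger}. So does the idea of
choosing a local Galois element which acts through a Hecke correspondence of large but
bounded degree, and lemma~\ref{lem:gaps} is a version for arbitrary groups of his computation
with $2\times2$ matrices. He then uses results of Pila and Serre--Tate coordinates. Qiu uses
perfectoid spaces and global Serre--Tate coordinates. None of these enters our proof
of~\ref{thm:main}. The use of model-theoretic limits to turn proximity into incidence goes
back to Scanlon's work~\cite{Scanlon1}\cite{Scanlon2} on semi-abelian varieties.

Frobenius at a single prime was used by Moonen~\cite{Moonen2} and Yafaev~\cite{Yafaev} to prove
the Andr\'e--Oort conjecture for canonical lifts and their generalizations. The passage from
Hecke invariance and monodromy to special subvarieties is due to
Edixhoven--Yafaev~\cite{EY}; see also Klingler--Yafaev~\cite{KY}. For points which actually lie
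on $Z$, the finiteness assertion in~\ref{thm:main} is a case of Tsimerman's
theorem~\cite{Tsimerman}, which we do not use. Part (b) of~\ref{thm:siegel} is elementary and
generalizes the phenomenon found by Habegger. A local counterpart is discussed by
Howe--Klevdal~\cite{HK}. For earlier integrality results on CM values of nearly holomorphic
forms, which is the setting of~\ref{thm:splitting}, see Ichikawa~\cite{Ichikawa}.

\tableofcontents

\section{$p$-rigid points}\label{sec:rigid}

\subsection{} \emph{Conventions.}
We fix an isomorphism of fields $\bC\cong\bC_p$ and use it to identify the two. Thus $\bC$
has a $p$-adic absolute value $|\cdot|$, with $|p|=1/p$ and valuation ring $\cO$, and
$\Gal(\Qbar_p/\bQ_p)$ acts on $\bC$ by isometries preserving $\Qbar$. Distances and limits of
sequences are $p$-adic. Hodge structures, fundamental groups, and real Lie groups refer to
the usual topology. Varieties are over $\bC$ unless we say otherwise.

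Let $Z$ be a closed subvariety of a quasi-projective variety $S$. Choose a projective
embedding of $S$ and finitely many homogeneous equations $f_j$ for the closure of $Z$. We put
$\dist(x,Z)=\max_j|f_j(x)|$, where the coordinates of $x$ are scaled to have maximum absolute
value $1$. Our results hold for all such choices.

\subsection{} \emph{Shimura varieties.}\label{sub:shimura}
We refer to Deligne~\cite{Deligne}, Milne~\cite{Milne}, and Moonen~\cite{Moonen1}. Let $(G,X)$ be
a Shimura datum, let $X^+$ be a component of $X$, and let $G(\bQ)_+$ be its stabilizer in
$G(\bQ)$. It is enough for us to consider connected Shimura varieties
$S=\Gamma\backslash X^+$, where $\Gamma\subseteq G(\bQ)_+$ is a congruence subgroup.

A \emph{special subvariety} of $S$ is the image of a component $X_H^+\subseteq X^+$, for some
subdatum $(H,X_H)$. There are countably many of them, they are defined over $\Qbar$, and the
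notion depends only on the adjoint datum. Under a map induced by a morphism of data, images
of special subvarieties are special, and so are the components of their preimages. Every
irreducible closed subvariety $Z$ lies in a smallest special subvariety, for which we can take
$H$ to be the generic Mumford--Tate group on $Z$.

Let us call $S$ \emph{standard} if $(G,X)$ is a subdatum of the Siegel datum for
$\GSp(V)$, where $V=\bQ^{2g}$, and $\Gamma$ lies in the principal congruence subgroup of some
level $N\geq3$ prime to $p$. Then $S$ is smooth and has a finite unramified map to the fine
moduli space $\cA_{g,N}$, defined over $\Qbar$. We write $A_x$ for the abelian variety at $x$.
Every Shimura variety of abelian type has a finite surjective map from a standard one,
induced by an isomorphism of adjoint data.

\subsection{} \emph{The definition.}\label{sub:rigid}
Let $h\in X^+$ lie over a special point $x$. Its Hodge cocharacter $\mu$ factors through a
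smallest $\bQ$-subtorus $T$ of $G$, the Mumford--Tate group. Let
\[
\nu\in X_*(T)\otimes\bQ
\]
be the average of the conjugates of $\mu$ under $\Gal(\Qbar_p/\bQ_p)$. Let $F$ be the smallest
$\bQ$-subtorus of $T$ with $\nu\in X_*(F)\otimes\bQ$. We say that $x$ is \emph{$p$-rigid} if
$F$ and $T$ have the same invariants in the Lie algebra $\fg$ of $G$:
\[
\fg^F=\fg^T.
\]

A morphism of Shimura data carries $T$ and $F$ onto the corresponding tori of the image
point. The following properties are immediate from this.
\begin{enumerate}
\item Whether $x$ is $p$-rigid depends only on the adjoint datum.
\item A point of a subdatum is $p$-rigid there if it is $p$-rigid in $(G,X)$.
\item A point of a product is $p$-rigid if and only if its components are.
\item If $G$ is adjoint and nontrivial and $x$ is $p$-rigid, then $\nu\neq0$.
\end{enumerate}
For (d), note that $\mu$ acts nontrivially on $\fg$.

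In the standard case we identify $V$ with $H_1(A_x,\bQ)$, and $\mu$ has weight $1$ on
$H^{-1,0}$ and weight $0$ on $H^{0,-1}$. The next lemma, which is well known, says that $F$ is
then the Frobenius torus in the sense of Serre.

\begin{lemma}\label{lem:frobenius}
Let $x$ be a special point of a standard Shimura variety, and let $\pi$ be the Frobenius
endomorphism of a model of $\bar A_x$ over a finite field. Then every sufficiently divisible
power of $\pi$ lifts to an element of $T(\bQ)\subseteq\End^0(A_x)$ which generates a Zariski
dense subgroup of $F$.
\end{lemma}

\begin{proof}
Enlarge the finite field $\bF_q$. By the theory of complex multiplication~\cite{ST}, $\pi$
then lifts to an element of $T(\bQ)$. The Shimura--Taniyama formula (\cite{TateH}, lemme~5) says
that
\[
|\chi(\pi)|=|q|^{\ang{\chi,\nu}}
\]
for the weights $\chi$ of $T$ on $V$, and hence for all characters of $T$. Now $\chi$ is
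trivial on $F$ if and only if $\ang{\sigma\chi,\nu}=0$ for all $\sigma\in\Gal(\Qbar/\bQ)$, that
is, if and only if $\chi(\pi)$ is a unit at all places over $p$. In any case $\chi(\pi)$ is a
unit at the other finite places, and its archimedean absolute values are all equal. By the
product formula and Kronecker's theorem, $\chi$ is trivial on $F$ if and only if $\chi(\pi)$
is a root of unity. These roots of unity lie in the splitting field of $T$ and so have bounded
order. The lemma follows.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{proposition}\label{pro:siegel}
A CM point $A$ of $\cA_g$ is $p$-rigid if and only if $\End^0(A)=\End^0(\bar A)$.
\end{proposition}

\begin{proof}
We have $\End^0(A)=\End(V)^T$. By~\ref{lem:frobenius} and Tate's theorem~\cite{TateE}, for
$\ell\neq p$ we have
\begin{equation}\label{eq:tate}
\End^0(\bar A)\otimes\bQ_\ell=\End(V)^F\otimes\bQ_\ell.
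\end{equation}
So the two algebras agree if and only if no nonzero weight of $T$ on $\End(V)$ is trivial on
$F$. But up to a twist by the similitude character, $\End(V)$ is $V\otimes V$ and
$\mathfrak{sp}(V)$ is $\mathrm{Sym}^2V$, and these have the same set of weights.
\end{proof}

\subsection{} \emph{Ordinary and non-ordinary points.}
If $\bar A$ is ordinary, then $\ang{\chi,\nu}$ is $0$ or $1$ for every weight $\chi$ of $V$.
Since it is an average of zeros and ones, we have $\nu=\mu$. So $F=T$, and $A$ is $p$-rigid.

More generally, $A$ is $p$-rigid whenever $F=T$. It is also $p$-rigid whenever
$\End^0(\bar A)$ is commutative, for then both endomorphism algebras have dimension $2g$. This
is the case, for instance, if $\bar A$ is a simple abelian surface of $p$-rank one. On the
other hand, a product of CM elliptic curves is $p$-rigid only if it is ordinary. This is why no
further points appear in Habegger's theorem.

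\subsection{} \emph{$\mu$-ordinary points.}\label{sub:mu-ordinary}
Suppose $G$ is quasi-split over $\bQ_p$, and fix a Borel pair over $\bQ_p$. Let $\mu_0$ be the
dominant conjugate of $\mu$, and let $\bar\mu$ be the average of the Galois conjugates of
$\mu_0$, all of which are dominant. A special point is \emph{$\mu$-ordinary} if $\nu$ is
conjugate to $\bar\mu$. For Hodge type and hyperspecial level, $\nu$ is the Newton cocharacter
of the reduction, so this is the usual notion.

Let us show that such a point is $p$-rigid. We may assume $G$ is adjoint. The Killing form
gives a pairing on commuting cocharacters which is invariant under conjugation and under the
Galois group. By averaging, we have
\[
(\nu,\mu)=(\nu,\nu)=(\bar\mu,\bar\mu)=(\bar\mu,\mu_0).
\]
Now $\nu$ and $\mu$ are simultaneously conjugate to $\bar\mu$ and $w\mu_0$, for some $w$ in the
Weyl group. On the Weyl orbit of $\mu_0$, the function $(\bar\mu,\cdot)$ attains its maximum
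exactly on the orbit of $\mu_0$ under the stabilizer of $\bar\mu$. So we can take $w=1$. A root
$\alpha$ with $\ang{\alpha,\mu_0}>0$ is positive, and therefore $\ang{\alpha,\bar\mu}>0$. Hence
every element of $\fg_\bC$ fixed by $\nu$ is fixed by $\mu$. Since $\fg^F$ is defined over
$\bQ$, it is then fixed by all Galois conjugates of $\mu$, and so by $T$.

\subsection{} \emph{Non-example: new endomorphisms.}
Let us prove~\ref{thm:siegel}(b). Since the map $\cA_{g,N}\to\cA_g$ is finite, we may work on
$\cA_{g,N}$. Let $x$ be a CM point which is not $p$-rigid, and put $A=A_x$. We view $A$ as an
abelian scheme over the ring of integers $\cO_K$ of a finite extension of $W(\bar\bF_p)[1/p]$.

We have $\mathfrak{sp}(V)^F\neq\mathfrak{sp}(V)^T$. So by~(\ref{eq:tate}), there is an element
$b\in\End(\bar A)$ which is skew for the Rosati involution and does not lie in $\End^0(A)$. For
$m\geq1$, put
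\[
j_m=(1+p^mb)(1-p^mb)^{-1}\in\big(\End(\bar A)\otimes\bZ_{(p)}\big)^*.
\]
This is an automorphism of the polarized $p$-divisible group of $\bar A$. Use it to change the
identification of the special fiber of $A[p^\infty]$ with $\bar A[p^\infty]$. By the
Serre--Tate theorem (\cite{Katz}, 1.2.1), we obtain another principally polarized lift $A_m$ of
$\bar A$, and hence a point $x_m\in\cA_{g,N}(\cO_K)$ with the same reduction as $x$. By
construction, $j_m$ lifts to a quasi-isogeny between $A$ and $A_m$.

If we had $x_m=x$, then $j_m$ would lie in $\End^0(A)$, and so would
$p^mb=(j_m-1)(j_m+1)^{-1}$. Thus $x_m\neq x$. On the other hand, given $r$, the endomorphism
$p^mb$ lifts to $A[p^\infty]$ modulo $p^r$ for all large $m$ (\cite{Katz}, 1.1.3). Then $j_m$
lifts to an automorphism modulo $p^r$, and so $x_m\equiv x\bmod p^r$. Therefore $x_m$ converges
to $x$.

\section{Limit points}\label{sec:limits}

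\subsection{} \emph{Bounded sequences.}\label{sub:limits}
Fix a non-principal ultrafilter on $\bN$. The phrase ``for almost all $n$'' refers to it. The
ultrapower of $\bC$ is an algebraically closed field, and the classes of $p$-adically bounded
sequences form a valuation ring $R$ in it. The maximal ideal $\fm$ consists of the classes of
sequences tending to $0$ along the ultrafilter. The ring $R$ is henselian, and its residue
field $\Omega$ is an algebraically closed extension of $\bC$.

Let $W$ be a variety. A sequence of points $x_n\in W(\bC)$ defines a point of $W$ over the
ultrapower. We call the sequence \emph{bounded} if this point lies in $W(R)$. In that case its
reduction
\[
x_\infty\in W(\Omega)
\]
is the \emph{limit} of the sequence. By the \emph{closure} of $x_\infty$ we mean the smallest
closed subvariety $Z\subseteq W$, defined over $\bC$, with $x_\infty\in Z(\Omega)$. It is
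irreducible.

Morphisms preserve bounded sequences and their limits. Any lift of a bounded sequence along a
finite morphism is bounded, by the valuative criterion. Any lift of $x_\infty$ along an \'etale
morphism is the limit of a lift of the sequence, by Hensel's lemma.

Every sequence of special points on a Shimura variety of abelian type is bounded. Indeed, CM
abelian varieties have potentially good reduction~\cite{ST}, so the CM points of $\cA_{g,N}$
extend to $\cO$-points of its integral model. The general case follows using the finite maps
of~\ref{sub:shimura}.

\begin{theorem}\label{thm:limit}
Let $(x_n)$ be a sequence of $p$-rigid special points on a Shimura variety of abelian type.
Then the closure of $x_\infty$ is a special subvariety, and it contains $x_n$ for almost
all~$n$.
\end{theorem}

We prove this in~\ref{sub:proof}.

\subsection{} \emph{Deduction of~\ref{thm:main} and~\ref{thm:siegel}(a).}
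List the special subvarieties contained in $Z$ as $Y_1,Y_2,\dots$. The list may be finite or
empty. If~\ref{thm:main} is false, then for each $n\geq1$ there is a $p$-rigid special point
$x_n$ with $\dist(x_n,Z)<1/n$ which lies on no $Y_j$ with $j\leq n$. Then
$x_\infty\in Z(\Omega)$. By~\ref{thm:limit}, the closure of $x_\infty$ is one of the $Y_j$ and
contains infinitely many $x_n$. This contradiction proves~\ref{thm:main}. Together
with~\ref{pro:siegel}, it gives~\ref{thm:siegel}(a).

\section{Aside: the CM splitting has bounded denominators}\label{sec:splitting}

Here we prove~\ref{thm:splitting}. Under our identification of $\bC_p$ with $\bC$, the projector
$e$ is the projector onto $H^{1,0}$ along $H^{0,1}$.

\subsection{} \emph{Notation.}
Let $B$ be an abelian variety over $\bC$ which extends to an abelian scheme over $\cO$. Write
$\fl(B)$ for the Lie algebra of this abelian scheme and $M(B)$ for the dual of its first de Rham
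cohomology. These are free $\cO$-modules, covariant and additive in $B$, and there is a natural
surjection $M(B)\to\fl(B)$. After tensoring with $\bC$, it becomes the quotient of
$H_1(B,\bC)=H^{-1,0}\oplus H^{0,-1}$ by $H^{0,-1}$.

\begin{lemma}\label{lem:lie}
Let $B'$ be an abelian subvariety of a CM abelian variety $B$. Then
\[
p^2\big(\fl(B')_\bC\cap\fl(B)\big)\subseteq\fl(B').
\]
\end{lemma}

\begin{proof}
Let $u$ lie in the intersection. The exponential of the formal group of $B$ converges on
$p^2\fl(B)$, so $z\mapsto\exp(p^2zu)$ is a rigid-analytic map from the closed unit disc to $B$.
It takes values in $B'$ for small $z$, and hence for all $z$.

A rigid-analytic map from the disc to an abelian variety with good reduction lands in a single
residue polydisc. Indeed, it extends to a formal model of the disc whose special fiber is a
connected union of rational curves, and these are contracted. Since our map sends $0$ to $0$, it
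is therefore given, in coordinates on the formal group of $B'$, by power series with
coefficients in $\cO$. So its derivative at $0$, which is $p^2u$, lies in $\fl(B')$.
\end{proof}

\subsection{} \emph{Proof of~\ref{thm:splitting}.}
We pass to the dual, and write $e$ for the projector of $H_1(A,\bC)$ onto $H^{-1,0}$. Choose a
commutative semisimple algebra $E\subseteq\End^0(A)$ of degree $2g$. Let $L\subseteq\bC$ be the
field generated by the images of all homomorphisms $E\to\bC$, and let $\Delta$ be its
discriminant. Since $[L:\bQ]\leq(2g)!$, the $p$-adic valuation of $\Delta$ is bounded in terms
of $g$ and $p$. We will show that $p^2\Delta e$ preserves $M(A)$.

The space $H_1(A,\bC)$ is the sum of the $2g$ distinct characters of $E$, and $e$ commutes with
$E$. So $e$ is given by an idempotent of $E\otimes_\bQ L$, where $L$ acts by scalars. Let
$\cO_L\subseteq\cO$ be the ring of integers of $L$, and consider
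\[
B=A\otimes_\bZ\cO_L\cong A^{[L:\bQ]}.
\]
We have $E\otimes L\subseteq\End^0(B)$, so the idempotent $e$ cuts out an abelian subvariety $B'$
of $B$. We also have $M(B)=M(A)\otimes_\bZ\cO_L$ and $\fl(B)=\fl(A)\otimes_\bZ\cO_L$. The rule
$v\otimes a\mapsto av$ defines compatible $\cO$-linear maps
\[
m\colon M(B)\to M(A),\qquad m\colon\fl(B)\to\fl(A),
\]
which commute with $E\otimes L$ after tensoring with $\bC$.

Let $(a_i)$ be a basis of $\cO_L$, let $(a_i^*)$ be the dual basis for the trace form, and put
$\eta=\sum_i a_i^*\otimes a_i\in\bC\otimes_\bQ L$. This is the idempotent belonging to the given
embedding of $L$ in $\bC$. Thus $(1\otimes a)\eta=(a\otimes1)\eta$ for $a\in L$, and
$\sum_i a_i^*a_i=1$. Also $\Delta\eta\in\cO\otimes\cO_L$.

Now let $v\in M(A)$, and let $u$ be its image in $\fl(A)$. Put
\[
u'=\Delta\eta\cdot(u\otimes1)\in\fl(B).
\]
Then $m(u')=\Delta u$. Since $e$ acts as the identity on $\fl(A)_\bC$, and the two actions of
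$L$ agree on multiples of $\eta$, we have $eu'=u'$. So $u'\in\fl(B')_\bC$, and
$p^2u'\in\fl(B')$ by~\ref{lem:lie}. Lift $p^2u'$ to $M(B')$, and let $w$ be the image of the
lift under $M(B')\to M(B)\to M(A)$. Then $ew=w$, and $w$ maps to $p^2\Delta u$ in $\fl(A)$. The
only element of $H^{-1,0}$ with this image is $p^2\Delta ev$. Therefore
$p^2\Delta ev=w\in M(A)$. \qed

\section{Special subvarieties}\label{sec:special}

In this section $S$ is a standard Shimura variety.

\subsection{} \emph{The de Rham bundle.}\label{sub:derham}
Let $\cV$ be the first de Rham cohomology of the universal abelian variety over $S$, with its
Hodge subbundle $\Fil$ and its Gauss--Manin connection $\nabla$. A point of $X^+$ over $x$
identifies $\cV_x$ with the dual of $V_\bC$. So $G$ defines subgroups $G_x\subseteq\GL(\cV_x)$.
Their Lie algebras $\fg_x$ form an algebraic subbundle of $\End(\cV)$ which is stable under
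$\nabla$.

A special subvariety $Y$ is the image of a finite unramified map $Y_1\to S$, where
$Y_1=\Gamma_H\backslash X_H^+$ is again standard. In the same way, we have subgroups
$H_y\subseteq G_y$ for $y\in Y_1(\bC)$, whose Lie algebras $\fh_y$ form a bundle over $Y_1$. The
Kodaira--Spencer map
\[
\kappa\colon T_yS\longrightarrow\Hom(\Fil_y,\cV_y/\Fil_y)
\]
is the derivative of the period map. It is therefore injective, and it carries $T_yY_1$ onto the
image of $\fh_y$.

\subsection{} \emph{Crystalline cohomology.}\label{sub:crystalline}
We need two known facts. Let $A$ be an abelian variety over $\Qbar$ with good reduction at $p$.
\begin{enumerate}
\item There is a functorial isomorphism
$H^1_{\dR}(A)\otimes\bC\cong H^1_{\mathrm{cris}}(\bar A)\otimes\bC$. As $A$ varies in a residue
polydisc of $\cA_{g,N}$, these isomorphisms are fibers of a horizontal trivialization of $\cV$
over the polydisc. (See Berthelot--Ogus~\cite{BO}, \S2, and Ogus~\cite{Ogus}, \S3.)
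\item Under this isomorphism, every Hodge class in a space
$H^1(A)^{\otimes a}\otimes H_1(A)^{\otimes a}$ is fixed by a power of the Frobenius endomorphism
of $\bar A$.
\end{enumerate}
Fact (b) follows from the theorem of Blasius~\cite{Blasius} that the $p$-adic comparison
isomorphism matches the \'etale and de Rham realizations of a Hodge class. The \'etale
realization is fixed by an open subgroup of the Galois group~\cite{DeligneH}, so the de Rham
realization is crystalline and Frobenius invariant.

The reductive group $H$ contains the scalars, so it is the stabilizer of finitely many tensors
of the shape in (b) (\cite{DeligneH}, 3.1). They are Hodge classes at every point of $Y_1$. So
for $y\in Y_1(\Qbar)$ with good reduction, a power of Frobenius lies in $H_y$.

\begin{lemma}\label{lem:linear}
Let $H$ be a connected reductive subgroup of $\GL_m(\bC)$, with Lie algebra $\fh$. For a matrix
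$e$, let $e^\perp$ be its component orthogonal to $\fh$ under the trace form, and put
$Q(e)=\tr\big((e^\perp)^2\big)$.
\begin{enumerate}
\item On the idempotents which commute with some maximal torus of $H$, the function $Q$ takes
only finitely many values, and it vanishes only on those in $\fh$.
\item If $e$ is an idempotent with the same image as an idempotent $e_0\in\fh$, then $Q(e)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace form is nondegenerate on $\fh$, so $e^\perp$ is defined, and the map $e\mapsto e^\perp$
commutes with conjugation by $H$.

(a) Suppose $e$ commutes with a maximal torus of $H$, with Lie algebra $\ft$. Then $e-e^\perp$
is an element of $\fh$ fixed by the torus, and so it lies in $\ft$. It is therefore the
orthogonal projection of $e$ to $\ft$. Choose a basis in which $\ft$ and $e$ are both diagonal.
Then $\ft$ becomes a subspace of $\bC^m$ which is defined over $\bQ$ and is determined by $H$ up
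to a permutation of the coordinates, and $e$ becomes a vector of zeros and ones. So $e^\perp$ is
one of finitely many rational vectors, and $Q(e)$ is the sum of the squares of its entries.

(b) The difference $n=e-e_0$ satisfies $[e_0,n]=n$. Since $e^\perp=n^\perp$, we also have
$[e_0,e^\perp]=e^\perp$. Hence $Q(e)=\tr([e_0,e^\perp]e^\perp)=0$.
\end{proof}

\begin{proposition}\label{pro:special}
Let $(x_n)$ be a sequence of $p$-rigid special points of $S$, and let $Y$ be a special subvariety
with $x_\infty\in Y(\Omega)$. Then $x_n\in Y$ for almost all $n$.
\end{proposition}

\begin{proof}
Let us first choose nearby points on $Y$. Lift $x_\infty$ to $Y_1(\Omega)$. The map $Y_1\to S$ is
an unramified map of smooth varieties over $\Qbar$, so it is \'etale locally a closed immersion.
We can therefore find an affine variety $U$ and \'etale maps
\[
U\to S,\qquad (t_1,\dots,t_d)\colon U\to\bA^d,
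\]
all over $\Qbar$, such that the subvariety $U_0=\{t_1=\dots=t_c=0\}$ maps to $S$ through an
\'etale map $U_0\to Y_1$, and such that $x_\infty$ lifts to $U_0(\Omega)$. Here $c$ is the
codimension of $Y$. We may assume that $\Fil$ and $\cV/\Fil$ are free on $U$.

By Hensel's lemma, the sequence $(x_n)$ lifts to a point $x\in U(R)$ whose reduction lies in
$U_0(\Omega)$. For the same reason, there is a point $y=(y_n)\in U_0(R)$ with the same reduction
as $x$ and with $t_j(y)=t_j(x)$ for $j>c$. For almost all $n$, the point $y_n$ is defined over
$\Qbar$, because $x_n$ is. Let $\delta\in\fm$ generate the ideal $(t_1(x),\dots,t_c(x))$ of the
valuation ring $R$. We must show that $\delta=0$.

Write $\nabla_j$ for the covariant derivative along $\partial/\partial t_j$. Parallel transport
from $x_n$ to $y_n$ is the map $P_n\colon\cV_{x_n}\to\cV_{y_n}$ given on sections $v$ of $\cV$ by
Taylor's formula:
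\[
P_n\big(v(x_n)\big)=\sum_{k\in\bN^c}
\frac{t_1(x_n)^{k_1}\cdots t_c(x_n)^{k_c}}{k_1!\cdots k_c!}
\,(\nabla_1^{k_1}\cdots\nabla_c^{k_c}v)(y_n).
\]
To see that this converges, scale finitely many generators of the coordinate ring of $U$ so that
they are integral at almost all $y_n$. Over the $\cO$-algebra they generate, a basis of $\cV$
spans a module which is stable under the operators $p^a\nabla_j$, for some $a$. So the
derivatives above grow at most exponentially in $k$, uniformly in $n$. Thus the series converges
for almost all $n$, and we get an isomorphism $P\colon\cV_x\to\cV_y$ of $R$-modules with
\begin{equation}\label{eq:taylor}
P\big(v(x)\big)\equiv v(y)+\sum_{j\leq c}t_j(x)(\nabla_jv)(y)\pmod{\delta^2\cV_y}.
\end{equation}

Let $e_n\in\End(\cV_{y_n})$ be the transport under $P_n$ of the Hodge projector of $A_{x_n}$
onto $H^{1,0}$. The bundle $\cV$ comes from the integral model of $\cA_{g,N}$, so the sequence
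$(e_n)$ is bounded, by~\ref{thm:splitting}. It therefore defines an idempotent
$e\in\End_R(\cV_y)$, with image $P(\Fil_x)$.

Let us now show that $e\in\fh_y$. For almost all $n$, the disc joining $x_n$ to $y_n$ in the
coordinates $t_j$ maps into a single residue polydisc of $\cA_{g,N}$. So $A_{x_n}$ and $A_{y_n}$
have the same reduction, and by~\ref{sub:crystalline}(a), the map $P_n$ commutes with its
Frobenius endomorphism. Let $F_n\subseteq T_n\subseteq\GL(\cV_{y_n})$ be the transports of the two
tori attached to $x_n$. By~\ref{lem:frobenius} and~\ref{sub:crystalline}(b), a power of
Frobenius generates a dense subgroup of $F_n$ and lies in $H_{y_n}$. Hence
$F_n\subseteq H_{y_n}$.

Choose a maximal torus of $H_{y_n}$ containing $F_n$. Its Lie algebra lies in
$\fg_{y_n}^{F_n}$. But $P_n$ carries $\fg_{x_n}$ to $\fg_{y_n}$, and $x_n$ is $p$-rigid, so
\[
\fg_{y_n}^{F_n}=\fg_{y_n}^{T_n}.
\]
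Since $e_n$ lies in the Lie algebra of $T_n$, it commutes with this maximal torus. The pairs
$(\cV_{y_n},H_{y_n})$ are all isomorphic. So by~\ref{lem:linear}(a), the numbers $Q(e_n)$ lie in
a fixed finite set.

On the other hand, at every complex point of $U_0$ the Lie algebra of $H$ contains a projector
onto $\Fil$, namely the Hodge projector. By~\ref{lem:linear}(b), the regular function $Q$
vanishes identically on the variety of all projectors onto $\Fil$ over $U_0$. The reduction of
$e$ modulo $\fm$ is an $\Omega$-point of this variety. Therefore $Q(e_n)$ tends to $0$, and so it
equals $0$ for almost all $n$. By~\ref{lem:linear}(a) again, we have $e\in\fh_y$.

It remains to compare first-order terms. Let $v$ be a section of $\Fil$ over $U$, and write
$P(v(x))=v(y)+r$, where $r\in\delta\cV_y$. This element is fixed by $e$, so
\[
e\,v(y)=v(y)+r-er.
\]
The image of $e$ lies in $\Fil_y+\delta\cV_y$, and hence $er\in\Fil_y+\delta^2\cV_y$.
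By~(\ref{eq:taylor}), the image of $e$ in $\Hom(\Fil_y,\cV_y/\Fil_y)$ is therefore congruent to
\[
\sum_{j\leq c}t_j(x)\,\kappa(\partial/\partial t_j)
\]
modulo $\delta^2$. Now divide by the image of $\fh_y$. By~\ref{sub:derham}, the quotient is a free
$R$-module in which the elements $\kappa(\partial/\partial t_j)$, for $j\leq c$, are part of a
basis. The element $e$ maps to zero there. So every $t_j(x)$ with $j\leq c$ lies in $\delta^2R$.
Thus $\delta\in\delta^2R$, and since $\delta\in\fm$, we have $\delta=0$.
\end{proof}

\section{Hecke operators at $p$}\label{sec:hecke}

We write $\|\gamma\|$ for the largest absolute value of an entry of a matrix $\gamma$.

\begin{lemma}\label{lem:gaps}
Given an integer $w\geq1$ and a real number $B\geq1$, there is a real number $B'$ with the
following property. For every nontrivial cocharacter $\lambda$ of $\GL_m$ over $\bQ_p$ with
weights in $[-w,w]$, there is an $s\in\bQ_p^*$ such that $B\leq\|\lambda(s)\|\leq B'$.
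\end{lemma}

\begin{proof}
By Lagrange interpolation, there is a constant $C\geq1$ such that the coefficients of any
polynomial over $\bQ_p$ of degree at most $2w$ are bounded by $C$ times its supremum on any one
coset of $p\bZ_p$ in $\bZ_p$. We apply this to the entries of $s^w\lambda(s)$. Let $M_0$ be the
supremum of $\|\lambda(s)\|$ on $\bZ_p^*$, and for $i\geq1$ let $M_i$ be its supremum on
$1+p^i\bZ_p$. After an affine change of variable, we see that $M_i\leq CM_{i+1}$ for all $i\geq0$.
Also $M_i=1$ for large $i$.

If $M_0>B$, take the largest $i$ with $M_i>B$. Then $M_i\leq CB$, and any $s$ attaining $M_i$
will do. If $M_0\leq B$, then the coefficients of $\lambda$ are bounded by $CB$. Fix an integer
$a\geq0$ with $p^a\geq B$. Since $\lambda$ is nontrivial, one of the matrices $\lambda(p^{\pm a})$
has an eigenvalue of absolute value at least $p^a$. Its norm then lies between $B$ and
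$CBp^{aw}$.
\end{proof}

\subsection{} \emph{$p$-adic groups.}\label{sub:groups}
Let $J$ be an adjoint $\bQ_p$-simple group such that $J(\bQ_p)$ is not compact, and let $J^+$ be
the image in $J(\bQ_p)$ of the $\bQ_p$-points of its simply connected cover. Then $J^+$ is open,
normal, and of finite index, and it is simple as an abstract group (\cite{PR}, \S7.2). By a
theorem of Tits~\cite{Prasad}, every non-compact open subgroup of $J(\bQ_p)$ contains $J^+$.

\begin{proposition}\label{pro:hecke}
Let $(G,X)$ be a Shimura datum with $G$ adjoint. Let $K=K_pK^p$ be a neat compact open subgroup
of $G(\bA_f)$, and put $\Gamma=G(\bQ)_+\cap K$ and $S=\Gamma\backslash X^+$. Let $(x_n)$ be a
bounded sequence of special points of $S$, each with $\nu\neq0$, and let $Z$ be the closure of
$x_\infty$. Assume that the image of $\pi_1(Z^{\mathrm{sm}})$ in $\Gamma$ is Zariski dense in
$G$. Then there is a $\bQ$-simple factor $G_i$ of $G$ such that the preimage of $Z$ in $X^+$ is
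stable under the identity component $G_i(\bR)^+$.
\end{proposition}

\begin{proof}
Let $\cS$ be the inverse limit of the varieties $\Sh_{K_p'K^p}(G,X)$ over all open subgroups
$K_p'$ of $K_p$. It is a $K_p$-torsor over $\Sh_K(G,X)$, and it carries a right action of
$G(\bQ_p)$. Both $\cS$ and the action descend to the reflex field, by the theory of canonical
models. Choose $h_n\in X^+$ over $x_n$, and put $\tilde x_n=[h_n,1]\in\cS(\bC)$. This sequence is
bounded at each finite level, so it has a limit $\tilde x\in\cS(\Omega)$. Let $z$ be the
underlying point of the $\bC$-scheme $\cS$, and let
\[
\Delta=\{\gamma\in G(\bQ_p):z\gamma=z\}.
\]

Let us first show that $\Delta$ is open. The point $z$ lies over the generic point of $Z$, and
$\Delta\cap K_p$ is its decomposition group. Up to conjugacy, this is the closure in $K_p$ of the
image of $\pi_1(Z^{\mathrm{sm}})$. So it is a compact $p$-adic Lie group which is Zariski dense
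in $G_{\bQ_p}$, and its Lie algebra is therefore an ideal. If this ideal omitted a
$\bQ_p$-simple factor, the image of the group in that factor would be finite, contrary to density.
So $\Delta$ is open.

Let us now show that the normalizer of $\Delta$ is unbounded. Let $T_n$, $\mu_n$, $\nu_n$ be
attached to $h_n$ as in~\ref{sub:rigid}. A Galois conjugate of $\mu_n$ is determined by its
pairings with the weights of $T_n$ on $\fg$, and these lie in $\{-1,0,1\}$. So $\mu_n$ is defined
over a number field of bounded degree. Hence there is a single finite extension $k$ of $\bQ_p$ in
$\bC$ containing all these fields, and so also the reflex field of $(G,X)$. The norm of $\mu_n$
from $k$ to $\bQ_p$ is the cocharacter
\[
\lambda_n=[k:\bQ_p]\,\nu_n.
\]
It is nontrivial and defined over $\bQ_p$, and its weights on $\fg$ are at most $[k:\bQ_p]$ in
size. For $s\in\bQ_p^*\subseteq k^*$, let $\sigma\in\Gal(\Qbar_p/k)$ lift the local Artin symbol
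of $s$, suitably normalized. The reciprocity law defining canonical models (\cite{Milne}, \S12)
then reads
\begin{equation}\label{eq:reciprocity}
\sigma(\tilde x_n)=[h_n,\lambda_n(s)]=\tilde x_n\cdot\lambda_n(s).
\end{equation}

Embed $G$ in $\mathrm{SL}(\fg)$, fix a basis of $\fg$, and let $B\geq1$. By~\ref{lem:gaps}
and~(\ref{eq:reciprocity}), there are elements $\sigma_n\in\Gal(\Qbar_p/k)$ and
$\gamma_n\in G(\bQ_p)$ such that
\[
\sigma_n(\tilde x_n)=\tilde x_n\gamma_n\qquad\text{and}\qquad B\leq\|\gamma_n\|\leq B'.
\]
By compactness, they converge along the ultrafilter to elements $\sigma$ and $\gamma$, and
$\|\gamma\|\geq B$. The $\sigma_n$ are isometries, so together they define an automorphism
$\tilde\sigma$ of $\Omega$. Its restriction to $\bC$ is $\sigma$, because the Galois group acts
continuously on $\bC$. At each finite level, $\tilde x_n\gamma_n$ and $\tilde x_n\gamma$ agree for
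almost all $n$. Passing to the limit gives
\[
\tilde\sigma(\tilde x)=\tilde x\gamma
\]
as $\Omega$-points of the canonical model. Hence the points $z$ and $z\gamma$ of $\cS$ differ by
the automorphism of $\cS$ which $\sigma$ induces through its action on $\bC$. This automorphism
commutes with $G(\bQ_p)$. So $z$ and $z\gamma$ have the same stabilizer, which is to say that
$\gamma$ normalizes $\Delta$. Since $B$ was arbitrary, the normalizer is unbounded.

Since $G$ is adjoint, $G_{\bQ_p}$ is the product of its $\bQ_p$-simple factors. For one of them,
say $J$, the projection of the normalizer to $J(\bQ_p)$ is open and unbounded.
By~\ref{sub:groups}, it contains $J^+$. So $\Delta\cap J^+$ is an open normal subgroup of the
simple group $J^+$, and therefore $J^+\subseteq\Delta$.

Finally, let $G_i$ be the $\bQ$-simple factor of $G$ containing $J$, and let $\tilde G_i$ be its
simply connected cover. Let $\Theta$ be the set of elements of $\tilde G_i(\bQ)$ whose image in
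$G(\bA_f)$ lies in the open subgroup $J^+K$. Since $J(\bQ_p)$ is not compact, strong approximation
(\cite{PR}, theorem~7.12) implies that $\Theta$ is dense in $\tilde G_i(\bR)$. This group is
connected and maps onto $G_i(\bR)^+$.

Let $h\in X^+$ lie over a point of $Z$. The closure of $z$ in $\cS$ maps onto $Z$, so it contains
a point $[h,a]$ with $a\in K_p$. It is also stable under $J^+$. For $q\in\Theta$, we have
$[qh,a]=[h,q^{-1}a]$ and $q^{-1}a\in aJ^+K$. So $qh$ also lies over $Z$. As the preimage of $Z$ is
closed in $X^+$, it is stable under $G_i(\bR)^+$.
\end{proof}

\subsection{} \emph{Proof of~\ref{thm:limit}.}\label{sub:proof}
Let $Z$ be the closure of $x_\infty$. If we lift the sequence along a finite map, the closure of
the new limit maps onto $Z$. So by~\ref{sub:shimura} and~\ref{sub:rigid}(a), we may assume $S$ is
standard, and we may shrink $\Gamma$ at will.

Let $Y$ be the smallest special subvariety containing $Z$, attached to the generic Mumford--Tate
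group $H$ on $Z$. By~\ref{pro:special}, it contains almost all $x_n$. Lift these points to $Y_1$,
where they are still $p$-rigid by~\ref{sub:rigid}(b). The generic Mumford--Tate group on the
closure of the new limit is contained in $H$ and conjugate to it, so it equals $H$. Thus we may
assume that $G$ is the generic Mumford--Tate group on $Z$. It remains to show that $Z=S$.

Write $G^\ad=\prod_iG_i$, where the $G_i$ are $\bQ$-simple, and $X^+=\prod_iX_i^+$. Choose a
Shimura variety $S_i$ for each $G_i$, of level so small that every partial product of the $S_i$
is of the form considered in~\ref{pro:hecke}. After shrinking $\Gamma$, we have maps
$f_i\colon S\to S_i$.

Let us show that no $f_i$ is constant on $Z$. Suppose $f_i(Z)$ is a point $b\in S_i(\bC)$. Then
the points $b_n=f_i(x_n)$ converge $p$-adically to $b$ along the ultrafilter. Suppose further that
$b_n\neq b$ for almost all $n$. For each such $n$, choose $m(n)$ so that $b_{m(n)}$ is strictly
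closer to $b$ than $b_n$ is. The pairs $(x_n,x_{m(n)})$ are $p$-rigid special points of
$S\times S$, by~\ref{sub:rigid}(c), and $S\times S$ is standard for $\GSp(V\oplus V)$. Their limit
lies in $S\times_{S_i}S$, which is a finite union of special subvarieties. By~\ref{pro:special},
we have $b_n=b_{m(n)}$ for almost all $n$, a contradiction. So $b_n=b$ for almost all $n$, and $b$
is special. But then the generic Mumford--Tate group on $Z$ maps into a torus of $G_i$, whereas $G$
maps onto $G_i$.

Now we use the theorem of Deligne and Andr\'e~\cite{Andre}: the identity component of the Zariski
closure of the monodromy group of $Z^{\mathrm{sm}}$ is a normal subgroup of the derived group of
the generic Mumford--Tate group. Its image in $G^\ad$ is therefore a product of some of the $G_i$.
If $G_i$ were omitted, then on a finite \'etale cover of $Z^{\mathrm{sm}}$ the map $f_i$ would lift
to the bounded domain $X_i^+$, and so it would be constant. Hence the monodromy group is Zariski
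dense in $G^\ad$.

Let $\tilde Z$ be the preimage of $Z$ in $X^+$, and let $I$ be the set of indices $i$ such that
$\tilde Z$ is stable under $G_i(\bR)^+$. Then
\[
\tilde Z=\prod_{i\in I}X_i^+\times W,
\]
where $W$ is a closed analytic subset of $\prod_{i\notin I}X_i^+$ of pure dimension. Suppose $I$
omits some index. Let $f\colon S\to S'=\prod_{i\notin I}S_i$ be the projection, and let $Z'$ be
the Zariski closure of $f(Z)$. It is the closure of the limit of the bounded sequence $f(x_n)$.
These points are special, and they have $\nu\neq0$ by~\ref{sub:rigid}(c) and~(d). The monodromy
group of $Z'$ contains the projection of that of a dense open subset of $Z^{\mathrm{sm}}$, so it is
Zariski dense.

By~\ref{pro:hecke}, the preimage $\tilde Z'$ of $Z'$ is stable under $G_i(\bR)^+$ for some
$i\notin I$. Since this group is connected, it preserves every irreducible component of
$\tilde Z'$. But $W$ maps onto $f(Z)$ with discrete fibers, so $\dim W=\dim Z'$, and $W$ is a union
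of such components. Hence $i\in I$, which is absurd. Therefore $I$ contains every index,
$\tilde Z=X^+$, and $Z=S$. \qed

\section{Variants}\label{sec:variants}

\subsection{} \emph{Values of modular forms.}
Let $f$ be a scalar-valued Siegel modular form of genus $g$ over $\bC_p$, of any weight and level.
For a CM point $A$, let $|f(A)|$ denote the absolute value of $f(A,\omega)$, where $\omega$
generates the invariant $g$-forms on the integral model of $A$. Then the nonzero numbers $|f(A)|$,
as $A$ runs over the $p$-rigid points, are bounded away from zero. Indeed, if $|f(A_n)|$ tends to
$0$, then $f$ vanishes at the limit of the sequence, and so by~\ref{thm:limit} it vanishes at
almost all $A_n$.

\subsection{} \emph{Separation.}
Apply~\ref{thm:main} to the diagonal of $S\times S$, using~\ref{sub:rigid}(c). We find that the
distance between two distinct $p$-rigid special points of $S$ is bounded below by a positive
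constant. In the same way, for any fixed algebraic correspondence on $S$, a pair of $p$-rigid
points which is sufficiently close to the correspondence lies on it.

\subsection{} \emph{Remarks.}
The proof gives no way of computing $\varepsilon$. We have shown that $p$-rigidity is necessary only
for $\cA_g$. Finally, we have not treated Shimura varieties which are not of abelian type.
Proposition~\ref{pro:hecke} applies to them as it stands, but the boundedness of special points and
the proof of~\ref{pro:special} both use abelian varieties.

\end{document}
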